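# Locally flat surfaces of nearly minimal genus via null-homologous twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *locally flat genus* of a second homology class $\alpha$ in a 4-manifold is the least genus of a locally flat surface representing $\alpha$. Lee and Wilczyński computed it for even classes in simply connected 4-manifolds. We show that in every closed oriented 4-manifold, whatever its fundamental group, it is at most $|\alpha\cdot\alpha|/4$ plus a term linear in $\alpha$. Up to the linear term, this bound is sharp for all even classes. It is sharp in the same sense for all classes in aspherical 4-manifolds with cohomologically good fundamental group. In particular, in the 4-torus the locally flat genus is asymptotically half of the smooth genus.

## 1. Introduction

Given a closed, connected, oriented 4-manifold $X$ and a class $\alpha\in H_2(X;\mathbb Z)$, the *minimal genus problem* asks for the least genus of a closed, connected, oriented surface embedded in $X$ and representing $\alpha$. Allowing locally flat surfaces gives the *locally flat genus* $g^{\mathrm{top}}(\alpha)$. When $X$ is smooth, allowing only smooth surfaces gives the *smooth genus* $g^{\mathrm{sm}}(\alpha)$. See [DL] for a survey, and Table 1 for the notation used below.

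The first general lower bounds were found in 1971 by Rokhlin [Rok] and by Hsiang and Szczarba [HS], using branched covers. When $\alpha$ is divisible by two, their bound has leading term $|\alpha\cdot\alpha|/4$. Gauge theory often doubles this term for smooth surfaces, as in Kronheimer and Mrowka's proof of the Thom conjecture [KM]. Locally flat surfaces can be more efficient, as Rudolph first observed in $\mathbb{CP}^2$ [Rud]. Lee and Wilczyński [LW] then computed the locally flat genus of all even classes in simply connected 4-manifolds. For these classes, their formula gives $g^{\mathrm{top}}(\alpha)=|\alpha\cdot\alpha|/4+O(1)$.

Much less is known for other fundamental groups. Rokhlin's inequality has a version for any 4-manifold [LW, Theorem 2.1]. The matching construction, however, uses surgery in the complement of a surface. The group of that complement surjects onto $\pi_1(X)$, and the disk embedding theorem is available only for a restricted class of groups. To our knowledge, the growth rate of $g^{\mathrm{top}}$ has not been determined even for the 4-torus, where $g^{\mathrm{sm}}$ is known exactly [Nak].

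We avoid this difficulty by moving almost all of the genus of a surface into a single 4-ball, where it can be reduced using *null-homologous twists*. McCoy [McC] introduced these twists as a tool for bounding the topological 4-genus of links. His estimate for torus links has leading term $g_4^{\mathrm{top}}(T(p,q))\lesssim pq/3$, which Baader, Banfield and Lewark [BBL] improved to $7pq/27$. We need the coefficient $1/4$, and we need it for sums of torus links of both handednesses.

### Results

Throughout, $X$ is a closed, connected, oriented topological 4-manifold, and $\|\cdot\|$ is a fixed norm on $H_2(X;\mathbb R)$. Our first result places no condition on the fundamental group.

**Theorem 1.1.** *There is a constant $C$, depending only on $X$ and the norm, such that every $\alpha\in H_2(X;\mathbb Z)$ satisfies*
$$g^{\mathrm{top}}(\alpha)\le \frac{|\alpha\cdot\alpha|}{4}+C(\|\alpha\|+1).$$

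This raises the question of when the leading term is correct. Following Serre [Ser, I.2.6], a group is *cohomologically good* if every cohomology class of positive degree with finite coefficients vanishes on some finite-index subgroup. This notion is unrelated to goodness in the sense of Freedman.

**Theorem 1.2.** *Suppose that $\pi_1(X)$ is generated by $\rho$ elements and that one of the following holds:*

- *$\alpha$ is divisible by two, or*
- *$\pi_1(X)$ is cohomologically good, and $\alpha$ has even intersection number with every spherical class.*

*Then*
$$g^{\mathrm{top}}(\alpha)\ge \frac{|\alpha\cdot\alpha|}{4}-\frac{\chi(X)+|\operatorname{sign}(X)|}{2}-\rho+1 .$$

Together, the two theorems solve the locally flat minimal genus problem up to a linear error for a large class of manifolds.

**Corollary 1.3.** *If $X$ is aspherical and $\pi_1(X)$ is cohomologically good, then for all $\alpha\in H_2(X;\mathbb Z)$,*
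$$g^{\mathrm{top}}(\alpha)=\frac{|\alpha\cdot\alpha|}{4}+O(\|\alpha\|+1).$$

Surface groups and 3-manifold groups are cohomologically good, and so are extensions of one such group by another [Ser, GJZ, AFW]. Corollary 1.3 therefore covers aspherical surface bundles over surfaces, and circle bundles over aspherical 3-manifolds $M$. For $S^1\times M$, Kronheimer's adjunction inequality for smooth surfaces has leading term $|\alpha\cdot\alpha|/2$; see [Kro] and its extensions [FV, Nag]. The corollary shows that the optimal coefficient for locally flat surfaces is exactly half as large.

In the 4-torus, $g^{\mathrm{sm}}(\alpha)=|\alpha\cdot\alpha|/2+1$ for every $\alpha\neq0$. The locally flat counterpart is as follows.

**Corollary 1.4.** *There is a constant $C$ such that every nonzero $\alpha\in H_2(T^4;\mathbb Z)$ satisfies*
$$\frac{|\alpha\cdot\alpha|}{4}+1\le g^{\mathrm{top}}(\alpha)\le \frac{|\alpha\cdot\alpha|}{4}+1+C\sqrt{|\alpha\cdot\alpha|}.$$

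For multiples of a fixed class, no hypothesis is needed.

**Corollary 1.5.** *For every $X$ and every $\alpha\in H_2(X;\mathbb Z)$, we have $\lim_{k\to\infty} g^{\mathrm{top}}(k\alpha)/k^2=|\alpha\cdot\alpha|/4$.*

### Organization

Section 2 collects the definitions and prior results on twisting. In Section 3 we untwist an infinite family of torus links, and in Section 4 we reduce arbitrary sums of torus links to that family. Theorem 1.1 is proved in Section 5. Theorem 1.2 and the corollaries are proved in Section 6.

| Notation | Definition |
|---|---|
| $g^{\mathrm{top}}(\alpha)$, $g^{\mathrm{sm}}(\alpha)$ | least genus of a locally flat, respectively smooth, surface representing $\alpha$ |
| $g_4^{\mathrm{top}}(L)$ | least genus of a connected, oriented, locally flat surface in $B^4$ bounded by the link $L$ |
| $\operatorname{tu}(L)$ | least number of null-homologous twists converting $L$ to an unlink |
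| $c(L)$ | number of components of $L$ |
| $\langle L\rangle$ | concordance class of a knot obtained from $L$ by $c(L)-1$ band moves |
| $R(a,b)$, $S_k$ | the classes $\langle T(a,b)\rangle$ and $R(3^k,3^k)$ |

*Table 1. Notation used in this paper.*

## 2. Null-homologous twists and the topological 4-genus

All links and band moves are oriented.

**Definition 2.1.** A *null-homologous twist* on a link $L$ is a $\pm1$-surgery on an unknot in $S^3\setminus L$ whose total linking number with $L$ is zero. The *untwisting number* $\operatorname{tu}(L)$ is the least number of such twists needed to convert $L$ to an unlink.

A crossing change is a null-homologous twist. By Freedman's theorem, the algebraic genus of Feller and Lewark [FL] is an upper bound for $g_4^{\mathrm{top}}$, and it vanishes on unlinks. McCoy showed that a null-homologous twist changes the algebraic genus of a link by at most one [McC, Theorem 1]. This gives the following.

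**Theorem 2.2** ([FL], [McC]). *Every link satisfies $g_4^{\mathrm{top}}(L)\le\operatorname{tu}(L)$.*

Write $\Delta_n^2$ for the positive full twist on $n$ strands, and $x,y$ for the standard generators of the 3-strand braid group. We use one local move due to Baader, Banfield and Lewark.

**Proposition 2.3** ([BBL, Section 3]). *Replacing a subword $\Delta_3^4$ of a 3-braid word by $x^6$, or by $y^6$, changes the closure by two null-homologous twists.*

Null-homologous twists are compatible with satellite operations. McCoy used this in [McC, Section 4] to reprove an inequality of Feller, Miller and Pinzón-Caicedo [FMP]. We need a version for framed links. For a framed link $L$, let $L^{(m)}$ be the link obtained by replacing each component with $m$ coherently oriented parallel copies.

**Lemma 2.4.** *Let $L'$ be obtained from a framed link $L$ by a null-homologous twist, with the framing carried along. Then $L'^{(m)}$ is obtained from $L^{(m)}$ by a null-homologous twist. Moreover, the linking matrices of $L$ and $L'$ have the same row sums.*

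*Proof.* Take the parallel copies in a neighborhood of $L$ missing the twisting curve $\gamma$. The twist then carries $L^{(m)}$ to $L'^{(m)}$, and $\operatorname{lk}(\gamma,L^{(m)})=m\operatorname{lk}(\gamma,L)=0$.

Let $v$ be the vector of linking numbers of $\gamma$ with the components of $L$. The twist adds $\pm vv^T$ to the linking matrix. The entries of $v$ sum to zero, so the row sums do not change. ∎

## 3. An infinite family of torus links with small untwisting number

In this section we untwist the links $T(3^k,3^k)$. We begin with three strands. The next lemma is a link version of the untwisting of 3-strand torus knots in [BBL], and it uses their idea of cancelling two alternating braids against each other.

**Lemma 3.1.** *For all $N\geq 1$, we have $\operatorname{tu}(T(3,3N))\le 2N+5$.*

*Proof.* Write $\Delta=\Delta_3$, and use bars for inverses. The braid $\Delta^2=x^2yx^2y$ is central, so
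$$\Delta^2\bar x^5\bar y=\bar x^5\Delta^2\bar y=\bar x^2(\bar xy)x^2 .$$
Symmetrically, $\Delta^2\bar y^5\bar x=\bar y^2(\bar yx)y^2$. Put $u=\Delta^4\bar x^5\bar y$ and $v=\Delta^4\bar y^5\bar x$. For $k\ge0$ we then have
$$x^2u^k\bar x^2=\Delta^{2k}(\bar xy)^k,\qquad y^2v^k\bar y^2=\Delta^{2k}(\bar yx)^k .$$
Since $\bar xy$ and $\bar yx$ are inverse to each other,
$$\Delta^{4k}=x^2\,u^k\,\bar x^2\,y^2\,v^k\,\bar y^2 .$$

By Proposition 2.3, two twists replace a factor $u$ by $x\bar y$, and two twists replace a factor $v$ by $y\bar x$. After $4k$ twists we reach
$$x^2(x\bar y)^k\,\bar x^2\,y^2\,(y\bar x)^k\,\bar y^2 .$$
Four crossing changes delete the four squares and leave $(x\bar y)^k(y\bar x)^k=1$.

The link $T(3,3N)$ is the closure of $\Delta^{2N}$. If $N=2k$, we have used $2N+4$ twists. If $N=2k+1$, we first delete one factor $\Delta^2$ by three crossing changes, for a total of $2N+5$. ∎

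We now cable this sequence of twists. The recursion is modeled on that of [McC, Section 5], where the number of strands is halved at each step.

**Proposition 3.2.** *For all $k\geq0$,*
$$\operatorname{tu}(T(3^k,3^k))\le \frac{9^k-1}{4}+\frac{5(3^k-1)}{2}.$$

*Proof.* Let $U(n,N)=T(n,nN)$, the link formed by $n$ parallel copies of an $N$-framed unknot. Give each component of $L=U(3,N)$ the framing $N$. Then $L^{(m)}=U(3m,N)$, and every entry of the linking matrix of $L$ equals $N$.

Lemma 3.1 converts $L$ to a framed unlink. By Lemma 2.4, the row sums remain equal to $3N$, so each component of this unlink has framing $3N$. The same lemma shows that at most $2N+5$ null-homologous twists convert $U(3m,N)$ to a split union of three copies of $U(m,3N)$. Hence
$$\operatorname{tu}(U(3m,N))\le 2N+5+3\operatorname{tu}(U(m,3N)).$$
Since $U(1,N)$ is the unknot, iterating gives
$$\operatorname{tu}(U(3^k,1))\le\sum_{j=0}^{k-1}3^j(2\cdot3^j+5),$$
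which is the stated bound. ∎

## 4. Relationships between torus links in the concordance group

The links arising in Section 5 are split unions of positive and negative torus links and their close relatives. Estimating each piece separately would lose the cancellation between the two signs. We therefore show that, up to a linear error, a signed sum of torus links $T(a_i,b_i)$ depends only on the signed sum of the products $a_ib_i$. Cutting torus links like rectangles goes back to Baader [Baa]; we give a direct proof of the form we need.

Let $\mathcal C$ be the topological knot concordance group. For $\xi\in\mathcal C$, write $|\xi|$ for its topological 4-genus. This function is symmetric and subadditive. In this section, $\xi=\eta+O(m)$ means that $|\xi-\eta|$ is at most an absolute constant times $m$.

For each link $L$, fix a knot $K_L$ obtained from $L$ by $c(L)-1$ band moves, and let $\langle L\rangle\in\mathcal C$ be its class. For a braid $\beta$, let $\langle\beta\rangle$ denote the class of its closure.

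**Lemma 4.1.** *If $r$ band moves convert the split union $L_1\sqcup\dots\sqcup L_s$ to $L$, then*
$$\Big|\langle L\rangle-\sum_i\langle L_i\rangle\Big|\le\frac12\Big(r+c(L)+\sum_ic(L_i)\Big).$$

*Proof.* Starting from $K_{L_1}\#\cdots\#K_{L_s}$, we reach the split union of the $K_{L_i}$ by $s-1$ band moves. We then reach the split union of the $L_i$ by $\sum_i(c(L_i)-1)$ moves, the link $L$ by $r$ moves, and $K_L$ by $c(L)-1$ moves. The trace of these moves is a connected cobordism between knots, and its genus is half the number of bands. ∎

Similarly, if $-L$ is the reversed mirror image of $L$, then $\langle -L\rangle=-\langle L\rangle+O(c(L))$.

For $n$-strand braids $\beta$ and $\beta'$, the closure of $\beta\beta'$ is obtained from the split union of the two closures by $n$ band moves. Lemma 4.1 therefore gives the well-known estimate (compare [BK])
$$|\langle\beta\beta'\rangle-\langle\beta\rangle-\langle\beta'\rangle|\le 2n. \tag{1}$$

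For $a,b\ge1$ put $R(a,b)=\langle T(a,b)\rangle$, and put $R(a,b)=0$ if $ab=0$. Since $T(a,b)=T(b,a)$, inequality (1) gives
$$R(a,b)=R(b,a),\qquad |R(a,b+b')-R(a,b)-R(a,b')|\le 2a. \tag{2}$$

Set $S_k=R(3^k,3^k)$. By (2),
$$S_{k+1}=9S_k+O(3^k). \tag{3}$$
Attaching $3^k-1$ bands to a connected surface bounded by $T(3^k,3^k)$ raises its genus by at most $3^k-1$. So Theorem 2.2 and Proposition 3.2 give
$$|S_k|\le \frac{9^k}{4}+4\cdot3^k. \tag{4}$$

**Lemma 4.2.** *Let $m=3^k$, and let $a,b,c\ge0$ be integers with $a,b<3m$ and $c<9m$. There are integers $c_0,\dots,c_k\in[0,16]$ such that*
$$\sum_{j=0}^kc_j9^j=ab+mc\qquad\text{and}\qquad R(a,b)+R(m,c)=\sum_{j=0}^kc_jS_j+O(m).$$

*Proof.* Write $a=a'm+a_0$ and $b=b'm+b_0$, with $a',b'\in\{0,1,2\}$ and $0\le a_0,b_0<m$. Put $\ell=a'b+b'a_0+c$, so that $\ell<17m$. A bounded number of applications of (2) gives
$$\begin{aligned}
R(a,b)+R(m,c)&=a'R(m,b)+b'R(m,a_0)+R(a_0,b_0)+R(m,c)+O(m)\\
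&=R(m,\ell)+R(a_0,b_0)+O(m).
\end{aligned}$$
Now write $\ell=c_km+\ell_0$ with $0\le\ell_0<m$. Then $c_k\le16$, and
$$R(m,\ell)=c_kS_k+R(m,\ell_0)+O(m),\qquad ab+mc=c_k9^k+a_0b_0+m\ell_0 .$$

If $k=0$, then $a_0=b_0=\ell_0=0$ and we are done. Otherwise, (2) gives
$$R(m,\ell_0)=3R(m/3,\ell_0)+O(m)=R(m/3,3\ell_0)+O(m).$$
The triple $(a_0,b_0,3\ell_0)$ satisfies the hypotheses of the lemma for $m/3$, so we may repeat the argument. The errors form a geometric series with sum $O(m)$. ∎

**Proposition 4.3.** *For each $r\geq1$ there is a constant $C_r$ with the following property. Let $n\geq1$, let $a_i,b_i\in[0,n]$ be integers, and let $\varepsilon_i=\pm1$, for $1\le i\le r$. Then*
$$\Big|\sum_{i=1}^r\varepsilon_iR(a_i,b_i)\Big|\le\frac14\Big|\sum_{i=1}^r\varepsilon_ia_ib_i\Big|+C_rn .$$

*Proof.* Put $Q=\sum_i\varepsilon_ia_ib_i$. After changing all signs if necessary, we may assume $Q\ge0$. Let $M$ be the largest integer with $9^M\le rn^2$.

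Apply Lemma 4.2 to each term, with $c=0$ and $3^k\le n<3^{k+1}$. We obtain integers $c_0,\dots,c_M$ with $|c_j|\le16r$ such that
$$\sum_jc_j9^j=Q,\qquad \sum_i\varepsilon_iR(a_i,b_i)=\sum_jc_jS_j+O(rn).$$

Since $Q\le rn^2<9^{M+1}$, we can also write $Q=\sum_{j=0}^Me_j9^j$ with digits $0\le e_j\le 8$. Put $d_j=c_j-e_j$, and for $0\le j\le M+1$ put
$$u_j=9^{-j}\sum_{i<j}d_i9^i .$$
Because $\sum_id_i9^i=0$, each $u_j$ is an integer and $u_0=u_{M+1}=0$. We also have $|u_j|\le 3r$ and $d_j=9u_{j+1}-u_j$. By (3),
$$\sum_{j=0}^M d_jS_j=\sum_{j=0}^{M-1}u_{j+1}(9S_j-S_{j+1})=O(r3^M).$$

Finally, (4) gives $\big|\sum_je_jS_j\big|\le Q/4+O(3^M)$. The proposition follows, since $3^M\le\sqrt r\,n$. ∎

We need one more family of links. Let $H(a,b)$ consist of $a$ parallel $0$-framed copies of one component of the positive Hopf link, together with $b$ such copies of the other. It is the closure of the braid $h$ in which a block of $a$ strands circles once around a block of $b$ strands. We have $\Delta_{a+b}^2=\Delta_a^2\Delta_b^2h$, where the first two factors twist the two blocks. Inequality (1) and Lemma 4.1 then give
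$$\langle H(a,b)\rangle=R(a+b,a+b)-R(a,a)-R(b,b)+O(a+b). \tag{5}$$

## 5. An inequality relating the locally flat genus and the self-intersection number

We are now ready to construct surfaces in $X$.

**Theorem 1.1.** *There is a constant $C$, depending only on $X$ and the norm, such that every $\alpha\in H_2(X;\mathbb Z)$ satisfies $g^{\mathrm{top}}(\alpha)\le |\alpha\cdot\alpha|/4+C(\|\alpha\|+1)$.*

*Proof.* The complement of a point in $X$ has a smooth structure [FQ, Section 8.2] and has the same second homology as $X$. In this complement, fix closed, connected, oriented, smoothly embedded surfaces $F_1,\dots,F_s$ whose classes generate $H_2(X;\mathbb Z)$. Choose them to meet only in transverse double points, which we call *crossings*. Fix a section $\nu_i$ of the normal bundle of each $F_i$, with nondegenerate zeros away from the crossings.

We may choose the tubular neighborhoods and the sections to be standard in coordinates $(z,w)\in\mathbb C^2$ near each of these finitely many points:

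- Near a zero of $\nu_i$, we have $F_i=\{w=0\}$, and $\nu_i(z)$ is $z$ or $\bar z$.
- Near a crossing, the two surfaces are the coordinate planes, and the two sections are constant and real.

Write $\alpha=\sum_ia_i[F_i]$ with $|a_i|\le n$, where $n\ge1$ is at most a constant times $\|\alpha\|+1$. For the rest of the proof, implied constants may depend on the fixed choices above, but not on $\alpha$. Reversing some of the $F_i$ changes only the signs of the crossings, so we may assume that all $a_i\ge0$.

**Procedure:**

1. Replace $F_i$ by the graphs of $t\nu_i$ for $a_i$ distinct small positive values of $t$. The union $Z$ of all these surfaces is a cycle representing $\alpha$. It is embedded outside small balls around the zeros and the crossings. We disregard any ball that misses $Z$.

2. Record the links in which $Z$ meets the boundaries of the balls. At a zero $p$ of $\nu_i$, the link is $T(a_i,a_i)$ or its mirror image, according to the sign $\varepsilon_p$ of the zero. At a crossing $p$ of $F_i$ and $F_j$, the link is $H(a_i,a_j)$ or its mirror image, according to the sign $\varepsilon_p$ of the crossing. Complex conjugation shows that all of these links are isotopic to their reverses. Also,
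$$\alpha\cdot\alpha=\sum_{\text{zeros}}\varepsilon_pa_i^2+\sum_{\text{crossings}}2\varepsilon_pa_ia_j. \tag{6}$$

3. Join the balls into a single 4-ball $B$ by thickening arcs disjoint from $Z$. The link $L=Z\cap\partial B$ is the split union of the links in step 2, and $c(L)=O(n)$. The part $\Sigma_0$ of $Z$ outside $B$ is an embedded surface with at most $sn$ components. Each component is a copy of some $F_i$ with a bounded number of disks removed, so $|\chi(\Sigma_0)|=O(n)$.

By Lemma 4.1 and equation (5), the class $\langle L\rangle$ is within $O(n)$ of
$$\sum_{\text{zeros}}\varepsilon_pR(a_i,a_i)+\sum_{\text{crossings}}\varepsilon_p\big(R(a_i+a_j,a_i+a_j)-R(a_i,a_i)-R(a_j,a_j)\big).$$
This sum has a bounded number of terms, and all of its parameters are at most $2n$. By (6), the corresponding signed sum of products equals $\alpha\cdot\alpha$. Proposition 4.3 therefore gives
$$|\langle L\rangle|\le \frac{|\alpha\cdot\alpha|}{4}+O(n).$$

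Attach $c(L)-1$ bands to a minimal genus locally flat surface for $K_L$. The result is a locally flat surface $\Sigma_1\subset B$ with boundary $L$ and
$$\chi(\Sigma_1)=2-2|\langle L\rangle|-c(L).$$
If there are no balls, we take $\Sigma_1$ to be empty.

The closed surface $\Sigma_0\cup\Sigma_1$ differs from $Z$ by a cycle in $B$, so it represents $\alpha$. Connect its components by at most $sn$ tubes. We obtain a connected, oriented, locally flat surface representing $\alpha$, of genus at most $|\alpha\cdot\alpha|/4+O(n)$. ∎

**Note.** The linear term cannot be omitted in general. Let $F$ be a closed surface of genus $h\ge2$, and let $\alpha=k[F\times\mathrm{pt}]$ in $F\times F$, with $k\geq1$. Then $\alpha\cdot\alpha=0$. Any surface representing $\alpha$ maps to $F$ with degree $k$, so its genus is at least $k(h-1)+1$.

## 6. Lower bounds from finite covers

The branched cover method requires a divisible class. A primitive class can nevertheless become divisible in a finite cover, and all of the error terms grow at most linearly in the degree of the cover. Finite covers were used to sharpen smooth genus bounds in [FV, Nag].

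We first record the form of Rokhlin's inequality that we need. It is a variant of known results [Rok, Gil, LW], and we include the proof because we allow disconnected surfaces.

**Lemma 6.1.** *Let $q$ be a power of a prime $p$. Let $Y$ be a closed, connected, oriented 4-manifold. Let $S\subset Y$ be a closed, oriented, locally flat surface with $c\ge1$ components whose class vanishes in $H_2(Y;\mathbb Z/q)$. Then*
$$\Big|\operatorname{sign}(Y)-\frac{2\lfloor q^2/4\rfloor}{q^2}\,S\cdot S\Big|\le\chi(Y)-\chi(S)+2b_1(Y;\mathbb F_p)+2c-2 .$$

*Proof.* The surface $S$ has a normal bundle [FQ, Section 9.3]; let $E$ be its exterior. Consider the exact sequence
$$H^1(E;\mathbb Z/q)\to H^0(S;\mathbb Z/q)\to H^2(Y;\mathbb Z/q).$$
The class $1\in H^0(S;\mathbb Z/q)$ maps to the Poincaré dual of $[S]$, which is zero. So there is a homomorphism $\pi_1(E)\to\mathbb Z/q$ sending every positive meridian to $1$. Let $\widehat Y\to Y$ be the associated branched cover.

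Put $j=\lfloor q/2\rfloor$ and $\omega=e^{2\pi ij/q}$, and let $V$ be the $\omega$-eigenspace of $H_2(\widehat Y;\mathbb C)$. By the $G$-signature theorem, the signature of $V$ is
$$\operatorname{sign}(Y)-\frac{2j(q-j)}{q^2}\,S\cdot S .$$
See [Rok] and [CG], and see [Wal, Chapter 14B] for the topological category. Since $j(q-j)=\lfloor q^2/4\rfloor$, it remains to bound $\dim V$.

The $\omega$-eigenspaces of $H_*(\widehat Y;\mathbb C)$ are the twisted homology groups $H_*(E;\mathbb C_\omega)$. They vanish in degrees $0$ and $4$. By duality, they have the same dimension $\beta$ in degrees $1$ and $3$. Their Euler characteristic is $\chi(E)$, so
$$\dim V=\chi(Y)-\chi(S)+2\beta .$$

Let $\mathcal O$ be the localization of $\mathbb Z[\omega]$ at the prime $(1-\omega)$. It is a discrete valuation ring with residue field $\mathbb F_p$. The twisted complex $C_*(E;\mathcal O)$ reduces modulo $1-\omega$ to the untwisted complex $C_*(E;\mathbb F_p)$, and $H_0(E;\mathcal O)\cong\mathbb F_p$. The universal coefficient theorem gives $\beta+1\le b_1(E;\mathbb F_p)$.

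The kernel of $H_1(E;\mathbb F_p)\to H_1(Y;\mathbb F_p)$ is spanned by the $c$ meridians. Hence $\beta\le b_1(Y;\mathbb F_p)+c-1$. ∎

**Proposition 6.2.** *Suppose that $\pi_1(X)$ is generated by $\rho$ elements, and let $q$ be a prime power. If the mod $q$ Poincaré dual of $\alpha$ pulls back to zero in some finite connected cover of $X$, then*
$$g^{\mathrm{top}}(\alpha)\ge\frac{\lfloor q^2/4\rfloor}{q^2}\,|\alpha\cdot\alpha|-\frac{\chi(X)+|\operatorname{sign}(X)|}{2}-\rho+1 .$$

*Proof.* Let $\Sigma$ be a connected locally flat surface of genus $g$ representing $\alpha$. Let $Y\to X$ be the given cover, of degree $N$, and let $S$ be the preimage of $\Sigma$. Then $[S]=0$ in $H_2(Y;\mathbb Z/q)$, and $S$ has at most $N$ components. By Schreier's formula, $b_1(Y;\mathbb F_p)\le N(\rho-1)+1$.

Signatures, Euler characteristics and self-intersection numbers are all multiplied by $N$ in the cover. Applying Lemma 6.1 and dividing by $N$ gives
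$$\Big|\operatorname{sign}(X)-\frac{2\lfloor q^2/4\rfloor}{q^2}\,\alpha\cdot\alpha\Big|\le\chi(X)+2g-2+2\rho ,$$
and the claim follows. ∎

*Proof of Theorem 1.2.* We apply Proposition 6.2 with $q=2$. If $\alpha$ is divisible by two, we use the trivial cover.

In the second case, write $\pi=\pi_1(X)$ and consider Hopf's exact sequence
$$0\to H^2(\pi;\mathbb Z/2)\to H^2(X;\mathbb Z/2)\to\operatorname{Hom}(\pi_2(X),\mathbb Z/2).$$
The mod $2$ dual of $\alpha$ vanishes on $\pi_2(X)$, so it comes from $H^2(\pi;\mathbb Z/2)$. Since $\pi$ is cohomologically good, this class vanishes on a finite-index subgroup. We use the corresponding cover. ∎

When $\pi_2(X)=0$, the parity condition holds for every class, so Corollary 1.3 follows from Theorems 1.1 and 1.2.

*Proof of Corollary 1.4.* Identify $H_2(T^4;\mathbb Z)$ with $\Lambda^2\mathbb Z^4$, and write $e_{ij}=e_i\wedge e_j$. The group $GL_4(\mathbb Z)$ acts by homeomorphisms of $T^4$, so it preserves $g^{\mathrm{top}}$. By the normal form for integral skew matrices, a nonzero class $\alpha$ is equivalent to $d(e_{12}+ke_{34})$ with $d\geq1$ and $k\ge0$. Here $d$ is the divisibility of $\alpha$ and $|\alpha\cdot\alpha|=2d^2k$, so these two numbers determine the orbit.

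If $k=0$, then $\alpha$ is represented by a torus, namely a circle times a knot of winding number $d$ in $S^1\times D^2$. It is not represented by a sphere, since $\pi_2(T^4)=0$. So we may assume $k\ge1$.

For the upper bound, put $m=\lfloor\sqrt k\rfloor$. The class
$$\alpha'=d\big(me_{12}+me_{34}+(k-m^2)e_{13}+e_{42}\big)$$
has divisibility $d$ and square $2d^2k$, so it lies in the orbit of $\alpha$. Its coefficients are at most $2d\sqrt k$. Theorem 1.1 applied to $\alpha'$ gives the bound.

For the lower bound, let $\Sigma$ be a locally flat surface of genus $g$ representing $\alpha$. The image of $\pi_1(\Sigma)$ in $\mathbb Z^4$ has some finite index $I$. Otherwise $\alpha$ would lie in the second exterior power of a subgroup of rank three, and would have square zero.

Now consider the cover $T^4\to T^4$ given by multiplication by $2^i$, with $i\ge1$. It has degree $16^i$. The preimage of $\Sigma$ represents an even class and has at most $I$ components. Lemma 6.1 gives
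$$16^i\,\frac{|\alpha\cdot\alpha|}{2}\le16^i(2g-2)+2I+6 .$$
Dividing by $16^i$ and letting $i\to\infty$, we obtain $g\ge|\alpha\cdot\alpha|/4+1$. ∎

*Proof of Corollary 1.5.* Theorem 1.1 shows that the upper limit is at most $|\alpha\cdot\alpha|/4$.

For the lower limit, let $q$ be the largest prime power dividing $k$. Only finitely many integers have all their prime power divisors below a given bound, so $q\to\infty$ as $k\to\infty$. Proposition 6.2, applied to $k\alpha$ and the trivial cover, gives
$$g^{\mathrm{top}}(k\alpha)\ge\Big(\frac14-\frac1{4q^2}\Big)k^2|\alpha\cdot\alpha|-C',$$
where $C'$ depends only on $X$. Dividing by $k^2$ completes the proof. ∎

**Note.** Some hypothesis on spherical classes is necessary in Theorem 1.2. The class $(1,k)$ in $S^2\times S^2$ has square $2k$ and is represented by a sphere.

Our results determine the leading term of the locally flat genus, but not its exact value. They also leave open the leading term for classes that meet some sphere an odd number of times. We end with these two problems.

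**Question 6.3.** Is $g^{\mathrm{top}}(\alpha)-|\alpha\cdot\alpha|/4$ bounded on $H_2(T^4;\mathbb Z)$?

**Question 6.4.** Consider the classes $\alpha$ that have intersection number one with some spherical class. Is $g^{\mathrm{top}}(\alpha)=O(\|\alpha\|+1)$ for these classes, whatever the fundamental group of $X$?
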